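\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\title[Bergman functions under collapsing]{On the lower bound estimates of Bergman functions over collapsing K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected complex manifold of dimension $n$. Let $(L,h)$ be a Hermitian holomorphic line bundle whose curvature $\omega\in 2\pi c_1(L)$ is a K\"ahler form. We assume throughout the paper that
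\begin{equation}\label{ric}
\Ric(\omega)\geq-\omega .
\end{equation}
We write $dV=\omega^n/n!$ for the volume form, $\mu=dV/\vol(M)$ for the normalized volume, $D$ for the diameter, and $\Delta=\operatorname{tr}_\omega\ddb$ for the Laplacian.

The pointwise norm of a section $S$ of $L^m$ is denoted by $|S|$, and $\|S\|^2_{L^2}=\int_M|S|^2dV$. Let $S_1,\dots,S_{N_m}$ be an orthonormal basis of $H^0(M,L^m)$. The Bergman function and the Bergman measure are
\[
\rho_m=\sum_{i=1}^{N_m}|S_i|^2,\qquad \beta_m=\frac1{N_m}\rho_m\,dV .
\]
On a fixed manifold, $m^{-n}\rho_m\to(2\pi)^{-n}$ by a theorem of Tian~\cite{T1}.

A positive lower bound for $\rho_m$ which holds over a whole class of manifolds is called a partial $C^0$ estimate. Tian~\cite{T2} proved one for K\"ahler--Einstein del Pezzo surfaces. Donaldson and Sun~\cite{DS} treated all dimensions under two-sided Ricci bounds, and Liu and Sz\'ekelyhidi~\cite{LS} removed the upper bound. Refinements are in~\cite{Zhang,Zhou}. All these results are for \emph{non-collapsed} manifolds. The power $m$, as well as the lower bound, depends on the volume of unit balls or on the diameter.

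Lu~\cite{Lu} studied what remains true under collapsing, in the case of Riemann surfaces. He showed that there is no uniform lower bound over the moduli space of hyperbolic surfaces. He also showed that the \emph{power} stays under control: there is an absolute constant $m_0$ beyond which $\rho_m$ has a lower bound, exponentially small in the reciprocal of the injectivity radius.

In higher dimensions, the lower bounds under collapsing which we know of use a model of the degeneration. The closest to ours is due to Y.~Li~\cite[\S6.3]{Li1},~\cite[\S4.1]{Li2}. Along a fixed algebraic degeneration $M_t$ of Calabi--Yau manifolds he extends sections from a point with a loss $e^{C|\log|t||}$, where $C$ and the admissible powers depend on the family. For Lagrangian fibrations, the concentration of sections on Bohr--Sommerfeld fibers is studied in~\cite{H,HY}.

In this paper we prove a lower bound in every dimension under~\eqref{ric} alone. There is no non-collapsing assumption, no bound on the degree $L^n$, and no algebraic family. The power and the constants depend only on $n$, and the geometry enters through a single number. Let $G$ be the Green function, normalized by
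\[
u(x)=\int_Mu\,d\mu-\int_MG(x,y)\Delta u(y)\,d\mu(y),\qquad\int_MG(x,y)\,d\mu(y)=0,
\]
and put
\[
T=\max(1,-\inf G).
\]
If $\Ric(\omega)\geq-D^{-2}\omega$, then $T\leq C(n)D^2$. This covers all polarized Calabi--Yau manifolds and all polarized metrics of nonnegative Ricci curvature.

Our bound degenerates along a divisor. A concession of this kind is to be expected if the power is to be independent of the volume of unit balls. Already on a non-collapsed limit space, the sections of $L^m$ vanish wherever $L^m$ is not Cartier. For the same reason, effective results on $M$ such as~\cite{AS} do not by themselves give uniform metric estimates.

The paper is arranged as follows. In \S2 we collect consequences of~\eqref{ric}. In \S3, which is the main step, we find $n+1$ sections of bounded degree whose Wronskian is not too small. In \S4 we deduce the lower bounds. In \S5 we apply them to the distribution of sections. In \S6 we show that the dependence on $T$ is optimal.

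Here are the main results. We put
\begin{equation}\label{m0}
q=6\,n!\,(n+5)^{2n},\qquad m_0=8n(n+2)q^n .
\end{equation}
\emph{The letter $C$ always denotes a positive constant depending only on $n$.}

\begin{theorem}\label{A}
There is a holomorphic section $\Omega$ of $K_M\otimes L^j$, for some $j\leq m_0$, with $\sup|\Omega|=1$, such that for all $m\geq m_0$,
\[
\rho_m\geq e^{-CT}m^n|\Omega|^2\quad\text{on }M,\qquad\text{and}\qquad
\int_M\Big|\log\frac{\rho_m}{m^n}\Big|\,d\mu\leq CT .
\]
\end{theorem}

The same $\Omega$ works for all singular weights. For a quasi-plurisubharmonic function $u$ and a point $x$ with $u(x)>-\infty$, put
\[
\rho_{m,u}(x)=\sup\Big\{|S(x)|^2e^{-u(x)}:\ S\in H^0(M,L^m),\ \int_M|S|^2e^{-u}dV\leq1\Big\}.
\]
We call $u$ $\omega$-psh if $\omega+\ddb u\geq0$. The second part of the next theorem is a uniform version of Demailly's approximation theorem~\cite{D2}.

\begin{theorem}\label{B}
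Let $m\geq m_0$.
\begin{enumerate}
\item If $m\omega+\ddb u\geq\lambda\omega$ with $\lambda\geq m_0$, then $\rho_{m,u}\geq e^{-CT}\lambda^n|\Omega|^2$ wherever $u>-\infty$.
\item For every $\omega$-psh function $u$ there is $S\in H^0(M,L^m)$ with
\[
\int_M\Big|u-\frac1m\log|S|^2\Big|\,d\mu\leq C\,\frac{T+\log m}{m}.
\]
\end{enumerate}
\end{theorem}

Under collapsing, $\beta_m$ can be nearly singular with respect to $\mu$. Nevertheless Tian's theorem holds uniformly in the weak sense.

\begin{theorem}\label{Cthm}
For all $m\geq m_0$ and all smooth real functions $\varphi$,
\[
\Big|\int_M\varphi\,d\beta_m-\int_M\varphi\,d\mu\Big|\leq CTm^{-1/4}\sup|\Delta\varphi| .
\]
\end{theorem}

The last theorem says that sections of a bounded power of $L$ see the geometry of $M$ at the scale of its diameter, however collapsed $M$ is.

\begin{theorem}\label{Dthm}
Assume in addition that $\Ric(\omega)\geq-D^{-2}\omega$. Let $m\geq m_0$, and let $F$ be a real $1$-Lipschitz function on $M$.
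\begin{enumerate}
\item We have $\big|\int_MF\,d\beta_m-\int_MF\,d\mu\big|\leq CDm^{-1/8}$.
\item There are $S,S'\in H^0(M,L^m)$ with
\[
\int_M\Big|F-\frac1{D\sqrt m}\log\Big|\frac S{S'}\Big|\Big|\,d\mu\leq CDm^{-1/4}.
\]
\item For every $x\in M$ there is $S\in H^0(M,L^m)$ with $\|S\|_{L^2}=1$ and
\[
\int_{M\setminus B(x,r)}|S|^2dV\leq CD^{-2}m^{-3/4},\qquad r=CDm^{-1/(16n+8)} .
\]
\end{enumerate}
\end{theorem}

For example, on every polarized Calabi--Yau $n$-fold the Ricci-flat distance functions are approximated in the mean, up to $\eps D$, by multiples of logarithms of rational functions $|S/S'|$. The degree $m$ needed depends only on $n$ and $\eps$.

The constant $C$ is not explicit, since Lemma~\ref{chart} uses compactness. We do not claim that the exponents of $m$ in the last two theorems are optimal.

\section{Preliminary estimates}

Since $T\geq1$, any constant depending only on $n$ can be absorbed in a factor $e^{CT}$. We shall do so without comment. Replacing $G$ by $G+T\geq0$ in Green's formula, we see that for continuous $u$ and a constant $A\geq0$,
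\begin{equation}\label{green}
\Delta u\geq-A\quad\Longrightarrow\quad\sup u\leq\int_Mu\,d\mu+AT .
\end{equation}
The inequality on the left may be understood in the sense of distributions.

\begin{lemma}\label{basic}
\begin{enumerate}
\item We have $C^{-1}\leq\vol(M)\leq e^{CT}$, and $\vol B(x,r)\geq e^{-CT}r^{2n}$ for $r\leq1$.
\item For $s\in H^0(M,L^k)$ and $r\leq k^{-1/2}$,
\[
|s(x)|^2\leq e^{CT}r^{-2n}\int_{B(x,r)}|s|^2dV,\qquad\sup|\nabla s|\leq C\sqrt k\,\sup|s| .
\]
\item For a nonzero holomorphic $d$-form $W$ with values in $L^k$, where $d\geq0$ and $k\geq1$,
\[
\int_M\log\frac{\sup|W|}{|W|}\,d\mu\leq nkT .
\]
\end{enumerate}
\end{lemma}

{\bf Proof.} (1) We have $\vol(M)=(2\pi)^nL^n/n!\geq C^{-1}$. By Laplacian comparison, $u=-(1+\operatorname{dist}(x,\cdot)^2)^{1/2}$ satisfies $\Delta u\geq-C$. By~\eqref{green}, the mean distance to any point $x$ is at most $CT$. Hence $D\leq CT$, and the rest follows from the Bishop--Gromov inequality.

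(2) The Bochner formulas and~\eqref{ric} give $\Delta|s|^2=|\nabla s|^2-nk|s|^2$ and $\Delta|\nabla s|^2\geq-Ck|\nabla s|^2$. The mean value inequality~\cite{SC} says that if $u\geq0$, $r\leq1$ and $\Delta u\geq-Cr^{-2}u$, then $u(x)$ is at most $C$ times the average of $u$ over $B(x,r)$. It needs no lower bound on the volume. Together with (1), it gives the first estimate. Integrating the first Bochner formula against the square of a cut-off function, we bound the average of $|\nabla s|^2$ over $B(x,k^{-1/2})$ by $Ck\sup|s|^2$. The mean value inequality then gives the second estimate.

(3) The trace of the curvature of $\Lambda^dT^*M$ involves only the Ricci tensor. Thus $\Delta\log(|W|^2+\eps)\geq-(nk+d)$. Apply~\eqref{green} and let $\eps\to0$.
\qed

\begin{lemma}\label{RR}
For $k\geq2$,
\[
N_k\leq k^nL^n+n,\qquad\Big|N_k-\frac{k^nL^n}{n!}\Big|\leq2(n+1)^{2n}k^{n-1}L^n .
\]
Moreover $N_k>0$ for some $k$ with $2\leq k\leq n+2$.
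\end{lemma}

{\bf Proof.} The first inequality is the nonnegativity of Fujita's $\Delta$-genus of the ample bundle $L^k$~\cite{F}. By~\eqref{ric} and Kodaira vanishing, $N_k=\chi(L^k)$ for $k\geq2$. So $N_k-k^nL^n/n!$ is a polynomial of degree less than $n$. Its absolute value at $k=2,\dots,n+1$ is at most $2(n+1)^nL^n$. Lagrange interpolation gives the second inequality. Finally, a polynomial of degree $n$ cannot vanish at $n+1$ points.
\qed

\medskip
We next show that holomorphic charts of radius $e^{-CT}$ exist at most points. Let $v(r)$ be the volume of an $r$-ball in the $2n$-dimensional hyperbolic space of Ricci curvature $-1$. For a small constant $\eps_0=\eps_0(n)$, put
\[
R_r=\{x\in M:\ \vol B(x,r)>(1-\eps_0)v(r)\}.
\]
By the Bishop--Gromov inequality, $R_r$ increases as $r$ decreases. Let $\mathbb B$ be the unit ball of $\C^n$.

\begin{lemma}\label{chart}
If $\eps_0$ is small enough, the following hold for $0<r\leq\eps_0$.
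\begin{enumerate}
\item Every $x\in R_r$ has a neighborhood $U\subset B(x,r)$ with a biholomorphic map $z:U\to\mathbb B$ such that $z(x)=0$ and $|dz|\leq C/r$.
\item $\vol(M\setminus R_r)\leq e^{CT}r^{1/2}$.
\end{enumerate}
\end{lemma}

{\bf Proof.} (1) After rescaling, a ball of almost maximal volume is Gromov--Hausdorff close to a Euclidean ball~\cite{CC}. We use \cite[Theorem~1.4]{LS}: if a K\"ahler ball $B(x,\eps^{-1})$ has $\Ric>-\eps$ and is $\eps$-close to the Euclidean ball, then $B(x,1)$ carries a holomorphic chart which is an $\eps'$-Gromov--Hausdorff approximation to its image, where $\eps'\to0$ as $\eps\to0$. The image of $B(x,1/2)$ then contains the ball of radius $1/4$ about the image of $x$. On $B(x,1/2)$ the differential of the chart is bounded by the Cheng--Yau gradient estimate. Rescaling gives (1).

(2) We claim that there is $\theta=\theta(n)\in(0,1/2)$ with the following property. For every $x$ and every $t\leq\theta$, the set $B(x,t)\setminus R_{\theta t}$ is covered by finitely many balls whose radii $t_j$ satisfy
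\begin{equation}\label{cover}
\theta t\leq t_j\leq t/2,\qquad\sum_jt_j^{2n-1/2}\leq t^{2n-1/2}.
\end{equation}

Otherwise there are counterexamples $(M_i,x_i,t_i)$ with $\theta_i\to0$. Rescale them so that $t_i$ becomes $1$, and pass to a pointed limit $Y$. Let $\Sigma\subset Y$ be the compact set of accumulation points of the sets $B(x_i,t_i)\setminus R_{\theta_it_i}$. We use the results of Cheeger and Colding~\cite{CC}. If the sequence collapses, then $Y$ has Hausdorff dimension at most $2n-1$. If it does not, then volumes of balls converge, so the volume density of $Y$ is at most $1-\eps_0$ on $\Sigma$. In that case $\Sigma$ lies in the singular set, whose dimension is at most $2n-2$.

In both cases $\Sigma$ is covered by finitely many open balls of radii $\tau_j\leq1/4$ with $\sum(2\tau_j)^{2n-1/2}\leq1$. For large $i$, balls of radii $2\tau_j$ in the rescaled $M_i$ give a cover as in~\eqref{cover}. This contradiction proves the claim.

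Now cover $M$ by at most $e^{CT}$ balls of radius $\theta$. Whenever a ball has radius $t\geq r/\theta$, replace it by the balls given by the claim. Since $R_{\theta t}\subset R_r$, the new family still covers $M\setminus R_r$. The process ends with radii $t_j<r/\theta$ such that $\sum t_j^{2n-1/2}\leq e^{CT}$. Hence $\vol(M\setminus R_r)\leq C\sum t_j^{2n}\leq e^{CT}r^{1/2}$.
\qed

\medskip
In these charts the metric is only bounded from below. This is enough for our purposes.

\begin{lemma}\label{euclid}
Let $z$ map a neighborhood $U\subset B(x,1)$ of $x$ biholomorphically onto a ball or polydisc of radius $R$ centered at $z(x)=0$. Assume $|dz|\leq\Lambda$, where $\Lambda\geq1$.
\begin{enumerate}
\item If $\Lambda t<R$, then $B(x,t)\subset\{y\in U:|z(y)|\leq\Lambda t\}$.
\item The Euclidean volume form is at most $C\Lambda^{2n}dV$.
\item If $\alpha$ is a holomorphic form on $U$, its coefficients in the coordinates $z$ are bounded by $C(\Lambda/R)^n\sup_U|\alpha|$ on $\{|z|\leq R/2\}$.
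\end{enumerate}
\end{lemma}

{\bf Proof.} The first two statements are immediate. Let $\omega_E\leq C\Lambda^2\omega$ be the Euclidean form, and let $d$ be the degree of $\alpha$. Diagonalizing $\omega_E$ and $\omega$ simultaneously, we get
\[
(\sqrt{-1})^{d^2}\alpha\wedge\bar\alpha\wedge\omega_E^{n-d}\leq C\Lambda^{2n-2d}(\sqrt{-1})^{d^2}\alpha\wedge\bar\alpha\wedge\omega^{n-d}.
\]
Integrate over $U$, use $\vol(U)\leq C$, and apply the Euclidean mean value inequality.
\qed

\medskip
We shall use the following form of H\"ormander's estimate, due to Demailly~\cite{D1}.

\begin{prop}\label{hor}
Let $M'$ be $M$ or a Stein open subset of $M$. Let $\Psi$ be a smooth function on $M'$ with $\Theta=l\omega+\Ric(\omega)+\ddb\Psi>0$. If $\alpha$ is a $\bar\pa$-closed $L^l$-valued $(0,1)$-form on $M'$, then $\bar\pa v=\alpha$ has a solution with
\[
\int_{M'}|v|^2e^{-\Psi}dV\leq\int_{M'}|\alpha|_\Theta^2\,e^{-\Psi}dV,
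\]
provided that the right side is finite. Here $|\cdot|_\Theta$ is the norm defined by $\Theta$ and $h^l$.
\end{prop}

\section{A lower bound estimate of Wronskians}

For $s_0,\dots,s_d\in H^0(M,L^k)$, put $f_j=s_j/s_0$ and $f=(f_1,\dots,f_d)$. The Wronskian
\[
W(s_0,\dots,s_d)=s_0^{d+1}df_1\wedge\dots\wedge df_d
=\sum_{j=0}^d(-1)^js_j\,\nabla s_0\wedge\cdots\widehat{\nabla s_j}\cdots\wedge\nabla s_d
\]
is a holomorphic $d$-form with values in $L^{(d+1)k}$. It is multilinear and alternating in the $s_j$.

\begin{theorem}\label{W}
For each $d=0,\dots,n$, there are $k\leq(n+2)q^d$ and $s_0,\dots,s_d\in H^0(M,L^k)$ such that
\begin{equation}\label{system}
\sup|s_0|=1,\qquad\sup|s_j|\leq1,\qquad\sup|W(s_0,\dots,s_d)|\geq e^{-CT}.
\end{equation}
\end{theorem}

The proof is by induction on $d$, and the case $d=0$ follows from Lemma~\ref{RR}. The idea of the inductive step is this. If no further section can be added, then every section of $L^{qk}$ is, up to a very small error, locally a function of the $d$ variables $f$. It then costs only about $q^d$ linear conditions to make a section very small near a point. Since $d<n$, we can do this at more than $2N_l$ points, where $l=(d+6)k$. Using the $q$-th root of such a section as a weight, we produce more independent sections of $L^l$ than there are. The counting is in the tradition of Siegel's lemma, and roots of sections serve as weights as in~\cite{AS}. The main difficulty, treated in Lemma~\ref{root}, is to find a section of $L^l$ whose weighted norm is under control.

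Suppose then that $s_0,\dots,s_d$ satisfy~\eqref{system}, and let $W$ be their Wronskian. For $0<a\leq a_0$, where $a_0=a_0(n)$ is small, put
\[
G_a=\{x\in R_{a^2}:\ |s_0(x)|\geq a,\ |W(x)|\geq a\}.
\]
By Lemma~\ref{basic}(3) and Lemma~\ref{chart}(2),
\begin{equation}\label{good}
\mu(M\setminus G_a)\leq\frac{CT}{\log(1/a)}+e^{CT}a .
\end{equation}

\begin{lemma}\label{adapted}
Every $x\in G_a$ has a neighborhood $U_x\subset B(x,a^2)$ on which $|s_0|\geq a/2$, and a biholomorphic map $\zeta=(\zeta',\zeta'')$ from $U_x$ onto the polydisc of radius $a^C$ in $\C^d\times\C^{n-d}$, such that
\[
\zeta(x)=0,\qquad\zeta'=f-f(x),\qquad|d\zeta|\leq a^{-C}.
\]
\end{lemma}

{\bf Proof.} By the gradient estimate, $|s_0|\geq a/2$ on $B(x,a^2)$. So $|f_j|\leq2/a$ and $|df_j|\leq Ca^{-2}$ there. Let $z$ be the chart of Lemma~\ref{chart} with $r=a^2$. We have $|df_1\wedge\dots\wedge df_d|(x)\geq a$ and $|dz|\leq Ca^{-2}$. Therefore some $d\times d$ minor of $\pa f/\pa z$ at $0$ has absolute value at least $a^C$. Let $\zeta''$ consist of the coordinates $z_i$ which do not occur in this minor. Then $\zeta\circ z^{-1}$ is bounded by $C/a$ on $\mathbb B$, and its Jacobian at $0$ has absolute value at least $a^C$. The lemma follows from the Cauchy estimates and the inverse function theorem.
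\qed

\medskip
For the rest of this section assume $d<n$, and put
\[
l=(d+6)k,\qquad p=2N_l+1,\qquad\nu=(n+1)q .
\]
By Lemma~\ref{RR} and~\eqref{m0}, we have $p\leq3(n+5)^nk^nL^n\leq e^{CT}$ and
\begin{equation}\label{count}
p\,\nu^d<\frac{(qk)^nL^n}{2\,n!}\leq N_{qk}.
\end{equation}
By~\eqref{good} and Lemma~\ref{basic}(3), we can fix $a=e^{-CT}$ such that
\begin{equation}\label{fixa}
\mu(G_a)\geq\tfrac34,\qquad\mu(|s|\leq a)\leq\tfrac14
\end{equation}
for every holomorphic section $s$ of $L^{qk}$ or $L^l$ with $\sup|s|=1$.

For $s\in H^0(M,L^{qk})$, put $g=s/s_0^q$ and
\[
W_s=W(s_0^q,s_0^{q-1}s_1,\dots,s_0^{q-1}s_d,s)=s_0^{q(d+2)}df_1\wedge\dots\wedge df_d\wedge dg .
\]
To complete the induction, it suffices to show that for some $\eta=e^{-CT}$ the following statement is false:
\begin{equation}\label{H}
\sup|W_s|\leq\eta\sup|s|\qquad\text{for all }s\in H^0(M,L^{qk}).
\end{equation}
In the next two lemmas we assume~\eqref{H}. The constants do not depend on $\eta$. When $d=0$, the space $\C^d$ is a point of measure one.

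\begin{lemma}\label{jets}
For every $x\in G_a$ there is a subspace $H_x\subset H^0(M,L^{qk})$ of codimension at most $\nu^d$ such that, for $s\in H_x$ and $r\leq e^{-CT}$,
\[
\sup_{B(x,r)}|s|\leq e^{CT}(r^\nu+\eta)\sup_M|s| .
\]
\end{lemma}

{\bf Proof.} In the coordinates of Lemma~\ref{adapted}, let $H_x$ consist of those $s$ for which $g(\zeta',0)$ vanishes to order at least $\nu$ at $\zeta'=0$. Suppose that $s\in H_x$ and $\sup|s|=1$. Then $|g|\leq e^{CT}$ on $U_x$, so $|g(\zeta',0)|\leq e^{CT}|\zeta'|^\nu$ by the Schwarz lemma. The derivatives $\pa g/\pa\zeta''$ are coefficients of $df_1\wedge\dots\wedge df_d\wedge dg$. By~\eqref{H} and Lemma~\ref{euclid}(3), they are bounded by $e^{CT}\eta$ on a ball $|\zeta|\leq e^{-CT}$. On this ball $|s|\leq|g|\leq e^{CT}(|\zeta|^\nu+\eta)$. Now use Lemma~\ref{euclid}(1).
\qed

\begin{lemma}\label{root}
There is a constant $A=A(n)$ with the following property. If $\eta\leq e^{-AT}$, then for every $s\in H^0(M,L^{qk})$ with $\sup|s|=1$ there is $t\in H^0(M,L^l)$ such that
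\[
\sup|t|=1,\qquad\int_M|t|^2|s|^{-2/q}dV\leq e^{AT}.
\]
\end{lemma}

We need a special case of Yomdin's quantitative Sard theorem~\cite{Y}.

\begin{prop}\label{sard}
Let $1\leq d\leq n$, let $\Phi:\mathbb B\to\C^d$ be holomorphic with $|\Phi|\leq1$, and let $0<\delta<1$. Call a point of $\frac12\mathbb B$ $\delta$-critical if the $d$-th singular value of $d\Phi$ there is at most $\delta$. Then the $\delta$-neighborhood of the image of the set of $\delta$-critical points has Lebesgue measure at most $C\delta^{1/2}$.
\end{prop}

Indeed, $\Phi$ is bounded in $C^{4n}$ on $\frac12\mathbb B$. Yomdin's theorem then covers this image by at most $C\delta^{-(2d-1)-2n/(4n)}$ balls of radius $\delta$.

\medskip
{\bf Proof of Lemma~\ref{root}.} We cut off $s_0^{d+6}$ where $g$ is small, and correct the result by Proposition~\ref{hor}. The weight will be concentrated near a fiber $f=c$, along which $g$ is almost locally constant.

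\emph{Step 1. The weights.} We work on the affine manifold $M'=\{s\,s_0\neq0\}$. Let $\chi$ be a smooth function of $|g|$, with values in $[0,1]$ and derivative at most $C/a$, which is $0$ for $|g|\leq a/4$ and $1$ for $|g|\geq a/2$. Put $\tau=\chi s_0^{d+6}$. For a small number $b>0$, to be chosen later, put
\[
P(w)=b^6(|w|^2+b^2)^{-d-3},\qquad w\in\C^d .
\]
By scaling,
\begin{equation}\label{kernel}
\int P\leq C,\qquad\int_{|w|\geq\delta}P\leq C\Big(\frac b\delta\Big)^6,\qquad\int\frac{(|w|^2+b^2)^2}{b^2}\,P\leq Cb^2 .
\end{equation}
For $c\in\C^d$, define $\Psi_c$ by
\[
e^{-\Psi_c}=P(f-c)\,|s_0|^{-2d-6}|s|^{-2/q}.
\]
On $M'$ we have $\ddb\log|s_0|^2=\frac1q\ddb\log|s|^2=-k\omega$. So the form $\Theta_c=l\omega+\Ric(\omega)+\ddb\Psi_c$ satisfies
\begin{equation}\label{theta}
\Theta_c\geq\omega+\frac{b^2}{(|f-c|^2+b^2)^2}\sum_{j=1}^d\sqrt{-1}\,df_j\wedge d\bar f_j .
\end{equation}
Let $E=\{a/4\leq|g|\leq a/2\}\subset M'$. Since $|s|^{2/q}=|g|^{2/q}|s_0|^2$, we have
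\begin{equation}\label{error}
\mathcal E(c):=\int_{M'}|\bar\pa\tau|^2_{\Theta_c}e^{-\Psi_c}dV\leq e^{CT}\int_E|s_0|^4|dg|^2_{\Theta_c}P(f-c)\,dV .
\end{equation}

By~\eqref{fixa} there is $x_0\in G_a$ with $|s(x_0)|>a$. On $U=U_{x_0}$ we have $|g|\geq|s|\geq a/2$, so $\tau=s_0^{d+6}$ there. Let $R=a^C$ be the radius in Lemma~\ref{adapted}, and let $Q\subset\C^d$ be the polydisc of radius $R/2$ about $f(x_0)$. For $c\in Q$ and $b\leq R/2$, Lemma~\ref{euclid}(2) gives
\begin{equation}\label{mainterm}
\mathcal M(c):=\int_U|\tau|^2e^{-\Psi_c}dV\geq e^{-CT}\int_{|w|<b}P\geq e^{-CT}.
\end{equation}
The constants in~\eqref{error} and~\eqref{mainterm} are independent of $b$.

\emph{Step 2. The choice of the fiber.} Let $\eps>0$ be smaller than a constant depending only on $n$. We claim that there is a set $\mathcal N\subset\C^d$, independent of $b$, such that
\begin{equation}\label{claim}
|\mathcal N|\leq e^{CT}\eps,\qquad\int_{\C^d\setminus\mathcal N}\mathcal E(c)\,dc\leq e^{CT}\big(\eps+\eps^{-C}(b^2+\eta^2)\big).
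\end{equation}

Put $r=\eps^{4q+6}$ and $\delta=(r^{2n}\eps)^2$. Choose a maximal $(r/C)$-separated subset $\{y_i\}$ of $Z=R_r\cap\{|s_0|\geq\eps\}$, and let $z_i$ be the charts of Lemma~\ref{chart} at these points. There are at most $e^{CT}r^{-2n}$ of them, and the sets $z_i^{-1}(\frac12\mathbb B)$ cover $Z$ by Lemma~\ref{euclid}(1). On $B(y_i,r)$ we have $|s_0|\geq\eps/2$, and so
\[
|g|\leq C\eps^{-q},\qquad|f-f(y_i)|\leq C\eps^{-2}r\leq1 .
\]
Let $\mathcal N$ be the union over $i$ of the $\delta$-neighborhoods of the sets of $\delta$-critical values of $f\circ z_i^{-1}$. If $d=0$, no point is critical and $\mathcal N$ is empty. Proposition~\ref{sard} gives the first inequality in~\eqref{claim}.

For the second, put
\[
I(x)=\int_{\C^d\setminus\mathcal N}|dg|^2_{\Theta_c}(x)\,P(f(x)-c)\,dc .
\]
By~\eqref{error} and Fubini's theorem, we have to estimate $\int_E|s_0|^4I\,dV$. By~\eqref{kernel} and~\eqref{theta}, $I\leq C|dg|^2$ everywhere. Also $|dg|\leq C\eps^{-q-1}$ where $|s_0|\geq\eps$. We divide $E$ into four parts.

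(i) The part where $|s_0|<\eps$. The form $\ddb\log(1+|g|^2)$ on $M'$ is the restriction of a closed positive current on $M$ cohomologous to $qk\omega$. Hence $\int_{\{|g|\leq1\}}|dg|^2dV\leq C\vol(M)$. This part contributes at most $e^{CT}\eps^4$.

(ii) The part where $|s_0|\geq\eps$, outside $R_r$. By Lemma~\ref{chart}(2), it contributes at most $e^{CT}r^{1/2}\eps^{-2q-2}=e^{CT}\eps$.

(iii) The points $x\in Z$ which are $\delta$-critical in one of the charts. Here $|f(x)-c|\geq\delta$ for all $c\notin\mathcal N$. So $I(x)\leq C\eps^{-2q-2}(b/\delta)^6\leq\eps^{-C}b^2$.

(iv) The remaining points $x\in Z$. Choose $i$ with $x\in z_i^{-1}(\frac12\mathbb B)$. At $x$ write
\[
dg=\sum_{j=1}^d\lambda_j\,df_j+\gamma,
\]
where $\gamma$ is orthogonal to the $df_j$ for the Euclidean metric of the chart. By the Cauchy estimates, $|\lambda|\leq C\eps^{-q}/\delta$. By~\eqref{H} and Lemma~\ref{euclid}(3), the Euclidean norm of $df_1\wedge\dots\wedge df_d\wedge dg$ at $x$ is at most $\eps^{-C}\eta$. So the Euclidean norm of $\gamma$ is at most $\delta^{-d}\eps^{-C}\eta$. Since $|dz_i|\leq C/r$, it follows that $|\gamma|_\omega\leq\eps^{-C}\eta$. Now~\eqref{theta} gives
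\[
|dg|^2_{\Theta_c}\leq2|\lambda|^2\,\frac{(|f-c|^2+b^2)^2}{b^2}+2|\gamma|_\omega^2 .
\]
By~\eqref{kernel}, $I(x)\leq\eps^{-C}(b^2+\eta^2)$.

Since $\vol(M)\leq e^{CT}$, these four estimates prove~\eqref{claim}.

Recall that $|Q|\geq e^{-CT}$. We choose first $\eps=e^{-C_1T}$, and then $b=e^{-C_2T}$, with $C_1$ and $C_2$ sufficiently large in terms of $n$. If $\eta\leq b$, then by~\eqref{mainterm} and~\eqref{claim} there is $c\in Q$ with
\[
\mathcal E(c)\leq\tfrac14\mathcal M(c).
\]

\emph{Step 3. The section.} By Proposition~\ref{hor} there is $v$ with $\bar\pa v=\bar\pa\tau$ and $\int|v|^2e^{-\Psi_c}dV\leq\frac14\mathcal M(c)$. The section $t=\tau-v$ is holomorphic on $M'$, and
\[
\int_{M'}|t|^2e^{-\Psi_c}dV\leq4\int_{M'}|\tau|^2e^{-\Psi_c}dV\leq4b^{-2d}(4/a)^{2/q}\vol(M)\leq e^{CT}.
\]
Since $|s_0|^2(|f-c|^2+b^2)\leq e^{CT}$, we have $e^{-\Psi_c}\geq e^{-CT}|s|^{-2/q}$. Hence $\int|t|^2|s|^{-2/q}dV\leq e^{CT}$. In particular $t$ is square integrable, so it extends holomorphically to $M$.

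If $|t|<\frac12|\tau|$ held everywhere on $U$, we would get $\int_U|v|^2e^{-\Psi_c}dV>\frac14\mathcal M(c)$. Therefore $\sup|t|\geq\frac12(a/2)^{d+6}\geq e^{-CT}$. Dividing $t$ by $\sup|t|$ proves the lemma.
\qed

\medskip
{\bf Proof of Theorem~\ref{W}.} Let $r=e^{-C_3T}$, where $C_3$ is to be chosen, and assume~\eqref{H} with $\eta=\min(e^{-AT},r^\nu)$.

Take any $p-1$ points $y_1,\dots,y_{p-1}\in G_a$. By~\eqref{count} there is $s\in\bigcap_iH_{y_i}$ with $\sup|s|=1$. Let $t$ be the section given by Lemma~\ref{root}. By Lemma~\ref{jets}, $|s|^{2/q}\leq e^{CT}r^{2n+2}$ on $B(y_i,r)$. So Lemma~\ref{basic}(2) gives
\[
|t(y_i)|^2\leq e^{CT}r^{-2n}\cdot r^{2n+2}\int_M|t|^2|s|^{-2/q}dV\leq e^{CT}r^2,
\]
where $C$ is independent of $C_3$. Fix $C_3$ so large that the right side is less than $(a/p)^2$. On the other hand, by~\eqref{fixa}, $|t|>a$ on at least half of $G_a$ in measure.

For $1\leq j\leq p$, let $O_j\subset M^p$ be the set of $(x_1,\dots,x_p)$ for which some $t_j\in H^0(M,L^l)$ satisfies
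\[
|t_j(x_j)|>a,\qquad|t_j(x_i)|<a/p\quad(i\neq j).
\]
This set is open. By the previous paragraph and Fubini's theorem, it contains at least half of $G_a^p$ in measure. So some $(x_1,\dots,x_p)$ belongs to $O_j$ for at least $p/2$ indices $j$. Restricted to these indices and written in unit frames, the matrix $(t_j(x_i))$ is strictly diagonally dominant. Hence the corresponding $t_j$ are linearly independent, and $N_l\geq p/2$. This contradicts $p=2N_l+1$. Thus~\eqref{H} is false for some $\eta\geq e^{-CT}$, and the induction is complete.
\qed

\section{Partial uniform estimates}

From now on $k$ and $s_0,\dots,s_n$ are given by Theorem~\ref{W} with $d=n$, and $W$ is their Wronskian. Note that $m_0\geq8nk$. We define
\[
\Omega=W/\sup|W|\in H^0(M,K_M\otimes L^{(n+1)k}).
\]
As in~\cite{Li1}, we pass from a lower bound on a Jacobian to the extension of sections by the Ohsawa--Takegoshi theorem. We use the following case of \cite[Theorem~2.8, formula~(2.6), Remark~2.9(b)]{D3}.

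\begin{prop}\label{OT}
Let $M'\subset M$ be a Stein open set. Let $\sigma$ be a holomorphic section of a Hermitian vector bundle of rank $n$ over $M'$, with $|\sigma|\leq1$, whose only zero is a transverse zero at $x$. Put $\psi=n\log|\sigma|^2$. Let $u$ be quasi-plurisubharmonic with $u(x)>-\infty$, and assume that
\[
m\omega+\Ric(\omega)+\ddb(u+\alpha\psi)\geq0\qquad\text{for }1\leq\alpha\leq2 .
\]
Then there is $S\in H^0(M',L^m)$ with $|S(x)|=1$ and
\[
\int_{M'}|S|^2e^{-u}dV\leq C\,|\Lambda^nd\sigma(x)|^{-2}e^{-u(x)} .
\]
\end{prop}

{\bf Proof of Theorem~\ref{B}(1).} We may assume $W(x)\neq0$. For this proof only, make a unitary change of $s_0,\dots,s_n$ so that $\sigma=(s_1,\dots,s_n)$ vanishes at $x$. This does not change $|W|$. Since $|W(x)|=|s_0(x)|\,|\Lambda^nd\sigma(x)|$, the zero is transverse and
\[
|\Lambda^nd\sigma(x)|\geq C^{-1}|W(x)|\geq e^{-CT}|\Omega(x)| .
\]
Let $M'$ be an affine Zariski neighborhood of $x$ which contains no other zero of $\sigma$. By the gradient estimate, $\ddb|\sigma|^2\leq C_4\omega$ for some $C_4=C_4(n)$. Put $B=\lambda/(4nC_4)$, and multiply the metric of $(L^k)^{\oplus n}$ by $B/(1+B|\sigma|^2)$. Then
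\[
\psi=n\log\frac{B|\sigma|^2}{1+B|\sigma|^2}\leq0,\qquad\ddb\psi\geq-n(k+C_4B)\omega\geq-\tfrac38\lambda\omega .
\]
Since $\lambda-1\geq\frac34\lambda$, Proposition~\ref{OT} applies. The change of metric multiplies $|\Lambda^nd\sigma(x)|^2$ by $B^n$. So we get $S$ with $|S(x)|=1$ and
\[
\int|S|^2e^{-u}dV\leq e^{CT}\lambda^{-n}|\Omega(x)|^{-2}e^{-u(x)} .
\]
As $u$ is bounded above, $S$ is square integrable and extends to $M$.
\qed

\medskip
{\bf Proof of Theorem~\ref{A}.} The pointwise bound is the case $u=0$, $\lambda=m$ of what we have just proved. The form $\Omega$ satisfies Lemma~\ref{basic}(3), so the negative part of $\log(m^{-n}\rho_m)$ has integral at most $CT$. The integral of the positive part is at most $\int m^{-n}\rho_m\,d\mu=m^{-n}N_m/\vol(M)\leq C$, by Lemma~\ref{RR}.
\qed

\medskip
{\bf Proof of Theorem~\ref{B}(2).} We may assume $\sup u=0$, so that $\int|u|\,d\mu\leq nT$ by Green's formula. Put $w=(m-m_0)u$. By part (1) with $\lambda=m_0$, we have $\rho_{m,w}\geq e^{-CT}|\Omega|^2$ almost everywhere. Also $\int\rho_{m,w}\,dV\leq N_m$. As in the previous proof,
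\[
\int_M|\log\rho_{m,w}|\,d\mu\leq C(T+\log m).
\]
Write $\rho_{m,w}=e^{-w}\sum|S_i|^2$, where the $S_i$ are orthonormal for the weighted norm. Let $S=\sum\xi_iS_i$, with independent standard complex Gaussian variables $\xi_i$. At almost every point, $|S|^2/\sum|S_i|^2$ is distributed as $|\xi_1|^2$. So some choice of the $\xi_i$ gives $\int\big|\log|S|^2-\log\sum|S_i|^2\big|\,d\mu\leq C$. For this choice,
\[
\int_M\big|\log|S|^2-mu\big|\,d\mu\leq C+\int_M|\log\rho_{m,w}|\,d\mu+m_0\int_M|u|\,d\mu\leq C(T+\log m).
\]
\qed

\section{The uniform distribution problem}

We prove Theorem~\ref{Cthm} by comparing the Gram determinants of two $L^2$ norms. On a fixed manifold this is the method of Berman, Boucksom and Witt Nystr\"om~\cite{BB,BBW}. To make it uniform, we use Theorem~\ref{B} to construct a triangular family which spans almost all of $H^0(M,L^m)$. The weights are made from sections of very high degree, for which we need the following result of Berman~\cite[Theorems~1.1 and~1.2]{Be}.

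\begin{prop}\label{berman}
Let $\phi$ be a smooth function, let $\phi_e$ be the largest $\omega$-psh function which is at most $\phi$, and let $\Gamma=\{\phi_e=\phi\}$. Then $\omega+\ddb\phi\geq0$ on $\Gamma$, and as $l\to\infty$,
\[
\frac{\vol(M)}{N_l}\rho_{l,l\phi}\longrightarrow1_\Gamma\frac{(\omega+\ddb\phi)^n}{\omega^n}\qquad\text{almost everywhere.}
\]
\end{prop}

By the mean value inequality, $\rho_{l,l\phi}\leq C_\phi l^n$, where $C_\phi$ depends on $M$ and $\phi$ but not on $l$. So the convergence also holds in $L^1$, and the limit is a probability density with respect to $\mu$. Suppose that $\Delta\phi\leq\delta$. By the inequality between the arithmetic and geometric means,
\begin{equation}\label{contact}
1_\Gamma\frac{(\omega+\ddb\phi)^n}{\omega^n}\leq e^\delta,\qquad\text{and hence}\qquad\mu(M\setminus\Gamma)\leq\delta .
\end{equation}

\begin{lemma}\label{select}
Let $\Delta\phi\leq\delta\leq1$, let $\gamma,\eps>0$, and let $x_1,\dots,x_i\in M$, where $i\geq0$. Let $Y\subset M$ be measurable with
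\[
\mu(Y)>2\delta+i\gamma^n/L^n .
\]
Then there are a point $x\in Y$ and an $\omega$-psh function $u\leq\phi$ such that $u(x)\geq\phi(x)-\eps$, and $u\leq\gamma\log\operatorname{dist}(x_j,\cdot)^2+O(1)$ for $j=1,\dots,i$.
\end{lemma}

{\bf Proof.} Consider the sections of $L^l$ which vanish to order at least $\gamma l$ at $x_1,\dots,x_i$. They form a subspace of codimension at most $(i\gamma^n/L^n+o(1))N_l$. Let $\rho'\leq\rho_{l,l\phi}$ be the Bergman function of this subspace for the weight $l\phi$. By Proposition~\ref{berman} and~\eqref{contact},
\[
\frac1{N_l}\int_Y\rho'\,dV\geq1-\frac{i\gamma^n}{L^n}-e^\delta(1-\mu(Y))-o(1).
\]
Since $e^\delta\leq1+2\delta$, the right side has a positive limit. So for large $l$ there are $x\in Y$ and a section $\sigma$ in the subspace, of weighted norm one, with $|\sigma|^2e^{-l\phi}\geq cl^n$ at $x$. Here $c>0$ is independent of $l$. We also have $|\sigma|^2e^{-l\phi}\leq C_\phi l^n$ everywhere. Take $u=\frac1l\log(|\sigma|^2/C_\phi l^n)$ with $l$ large.
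\qed

\medskip
{\bf Proof of Theorem~\ref{Cthm}.} We may assume that $|\Delta\varphi|\leq1$ and $\min\varphi=0$. By~\eqref{green}, $0\leq\varphi\leq2T$. We may therefore assume that $m$ is larger than any given constant depending on $n$. Replacing $\varphi$ by $\max\varphi-\varphi$, we see that it suffices to prove
\begin{equation}\label{goal}
\int_M\varphi\,d\beta_m\geq\int_M\varphi\,d\mu-CTm^{-1/4}.
\end{equation}
Put
\[
J=\lfloor m^{1/4}\rfloor,\quad\delta=\frac1J,\quad m'=m-m_0-Jk,\quad\gamma=\frac{J+n}{m'},\quad\kappa=\frac{\gamma^n}{L^n}.
\]
Then $m'\geq m/2$ and $\kappa\leq\delta$. By Lemma~\ref{RR},
\begin{equation}\label{ratio}
\binom{J+n}n\geq\frac{J^n}{n!}\geq(1-C\delta)\kappa N_m .
\end{equation}
We use the sets $G_a$ and Lemma~\ref{adapted} with $d=n$. By~\eqref{good}, we can choose $a=e^{-CJT}$ such that $\mu(G_a)\geq1-\delta$ and $a\leq m^{-2}$.

\emph{Step 1. The points.} Let $\varphi^*$ be the nonincreasing rearrangement of $\varphi$ on $(0,1)$, so that $\mu(\varphi\geq\varphi^*(t))\geq t$. Let $p=\lfloor(1-4\delta)/\kappa\rfloor$. For $1\leq j\leq p$, the set
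\[
Y_j=G_a\cap\{\varphi\geq\varphi^*(4\delta+(j-1)\kappa)\}
\]
has measure at least $3\delta+(j-1)\kappa$. Apply Lemma~\ref{select} successively, with $\phi=\delta\varphi$. We get points $x_j\in Y_j$ and $\omega$-psh functions $u_j\leq\delta\varphi$ such that $u_j(x_j)\geq\delta\varphi(x_j)-1/m$, and $u_j$ has the stated poles at $x_1,\dots,x_{j-1}$. Moreover
\begin{equation}\label{points}
\kappa\sum_{j=1}^p\varphi(x_j)\geq\int_{4\delta}^{4\delta+p\kappa}\varphi^*(t)\,dt\geq\int_M\varphi\,d\mu-10\delta T .
\end{equation}

\emph{Step 2. The sections.} Apply Theorem~\ref{B}(1) to $L^{m'+m_0}$ and the weight $m'u_j$. Since $|\Omega(x_j)|\geq a/C$, we get a section $t_j$ with $|t_j(x_j)|=1$ and
\[
\int_M|t_j|^2e^{-m'\delta\varphi}dV\leq\int_M|t_j|^2e^{-m'u_j}dV\leq e^{CJT-m'\delta\varphi(x_j)} .
\]
As $m'\gamma=J+n$, the finiteness of the middle integral forces $t_j$ to vanish to order greater than $J$ at $x_1,\dots,x_{j-1}$. For each multi-index $\alpha$ with $|\alpha|\leq J$, put
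\[
t_{j,\alpha}=t_j\,s_0^J\,(f-f(x_j))^\alpha\in H^0(M,L^m).
\]
There are $N'=p\binom{J+n}n$ of these sections. Write $\|S\|_*^2=\int|S|^2e^{-m'\delta\varphi}dV$. Since $|s_0^J(f-f(x_j))^\alpha|\leq(2/a)^J$,
\begin{equation}\label{upper}
\|t_{j,\alpha}\|_*^2\leq e^{CJ^2T-m'\delta\varphi(x_j)} .
\end{equation}

\emph{Step 3. The determinants.} On the polydisc $U_{x_j}$ choose a holomorphic frame $e_j$ of $L$ such that $e_j^k$ is a constant multiple of $s_0$ and $|e_j(x_j)|=1$. On $U_{x_j}$ we have $|s_0|\geq(1-Ca)|s_0(x_j)|$, so $|e_j|^m\geq1/2$. Let $\xi_{j,\alpha}(S)$ be the coefficient of $\zeta^\alpha$ in the Taylor series of $S/e_j^m$, where $\zeta=f-f(x_j)$. By the Cauchy estimates and Lemma~\ref{basic}(2),
\begin{equation}\label{functional}
|\xi_{j,\alpha}(S)|\leq a^{-CJ}\sup|S|\leq e^{CJ^2T}\|S\|_{L^2},\qquad|\alpha|\leq J .
\end{equation}
Order the pairs $(j,\alpha)$ first by $j$ and then by $|\alpha|$. The matrix $(\xi_{i,\alpha}(t_{j,\alpha'}))$ is then triangular. Its diagonal entries have absolute value $|s_0(x_j)|^J\geq a^J$. In particular the $t_{j,\alpha}$ are linearly independent, and $N'\leq N_m$. By~\eqref{functional} and Hadamard's inequality, their Gram determinant for $\|\cdot\|_{L^2}$ is at least $e^{-CJ^2TN'}$. Their Gram determinant for $\|\cdot\|_*$ is at most the product of the bounds~\eqref{upper}.

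Let $S_1,\dots,S_{N'}$ be a basis of their span which is orthonormal for $\|\cdot\|_{L^2}$ and orthogonal for $\|\cdot\|_*$. The quotient of the two Gram determinants does not depend on the basis. Hence
\[
\sum_i\log\|S_i\|_*^2\leq CJ^2TN'-m'\delta\binom{J+n}n\sum_j\varphi(x_j).
\]
By Jensen's inequality, $\log\|S_i\|_*^2\geq-m'\delta\int\varphi|S_i|^2dV$. Since $\varphi\geq0$, we obtain
\[
N_m\int_M\varphi\,d\beta_m\geq\sum_i\int_M\varphi|S_i|^2dV\geq\binom{J+n}n\sum_j\varphi(x_j)-\frac{CJ^3TN_m}{m}.
\]
Now~\eqref{goal} follows from~\eqref{ratio}, \eqref{points} and $\varphi\leq2T$, because $\delta$ and $J^3/m$ are at most $Cm^{-1/4}$.
\qed

\medskip
{\bf Proof of Theorem~\ref{Dthm}.} Under the present assumption, $G\geq-CD^2$ by~\cite[Theorem~3.2]{BM}. Also $D\geq C^{-1}$, since $\vol(M)\geq C^{-1}$. So $T\leq CD^2$. For $t\leq D^2$, the heat kernel $H_t$ satisfies~\cite{SC}
\[
H_t(x,y)+t|\pa_tH_t(x,y)|\leq\frac C{\vol B(x,\sqrt t)}\,e^{-\operatorname{dist}(x,y)^2/Ct}.
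\]
Integrating against $|F(y)-F(x)|$, we find that $F_t=e^{t\Delta}F$ satisfies
\[
|F_t-F|\leq C\sqrt t,\qquad|\Delta F_t|\leq C/\sqrt t .
\]

(1) Apply Theorem~\ref{Cthm} to $F_t$, with $\sqrt t=Dm^{-1/8}$.

(2) Take $\sqrt t=Dm^{-1/4}$ and $\phi=2Dm^{-1/2}F_t$. Then $|\Delta\phi|\leq Cm^{-1/4}$ and $\osc\phi\leq2D^2m^{-1/2}$. We have $0\leq\phi-\phi_e\leq\osc\phi$, so~\eqref{contact} gives $\int(\phi-\phi_e)\,d\mu\leq CD^2m^{-3/4}$. Let $S$ and $S'$ be the sections given by Theorem~\ref{B}(2) for $u=\phi_e$ and $u=0$ respectively. Then
\[
\int_M\Big|\phi-\frac2m\log\Big|\frac S{S'}\Big|\Big|\,d\mu\leq CD^2m^{-3/4}.
\]
Multiply by $\sqrt m/(2D)$, and use $|F_t-F|\leq CDm^{-1/4}$.

(3) Let $r=C_5Dm^{-1/(16n+8)}$, where $C_5$ is large. We may assume $r\leq D$. Take $F=\max(r-\operatorname{dist}(x,\cdot),0)$. By the Bishop--Gromov inequality, $\int F\,d\mu\geq C^{-1}D(r/D)^{2n+1}$. So by (1), $\int F\,d\beta_m\geq Dm^{-1/8}$ if $C_5$ is large enough.

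Let $\Pi$ be the orthogonal projection onto $H^0(M,L^m)$. The self-adjoint operator $S\mapsto\Pi(FS)$ on $H^0(M,L^m)$ has trace $N_m\int F\,d\beta_m$. So it has a unit eigenvector $S$ with eigenvalue $\lambda\geq Dm^{-1/8}$. By Proposition~\ref{hor},
\[
\lambda^2\int_{M\setminus B(x,r)}|S|^2dV\leq\|FS-\Pi(FS)\|^2_{L^2}\leq\frac1{m-1}\|\bar\pa F\otimes S\|^2_{L^2}\leq\frac1{m-1}.
\]
This proves (3).
\qed

\section{An example}

Flat tori show that the linear dependence on $T$ in Theorem~\ref{A}, and the linear dependence on $D$ in Theorem~\ref{Dthm}(1), cannot be improved for any fixed $m$.

\begin{prop}
In every dimension there are flat polarized tori $M_\ell$ with $D\to\infty$ as $\ell\to\infty$, and $1$-Lipschitz functions $F=F_{\ell,m}$, such that for each fixed $m$ and all large $\ell$,
\[
\int\log\frac{\rho_m}{m^n}\,d\mu\leq-\frac{D^2}{Cm},\qquad\int F\,d\mu-\int F\,d\beta_m\geq\frac D{Cm}.
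\]
Here $T\leq CD^2$.
\end{prop}

{\bf Proof.} Taking products with a fixed torus, we reduce to the case $n=1$. Let $M_\ell=\C/(\ell\mathbb Z+2\pi\sqrt{-1}\,\ell^{-1}\mathbb Z)$, with $z=x+\sqrt{-1}\,y$ and $\omega=dx\wedge dy=\ddb x^2$. For large $\ell$ the diameter is comparable to $\ell$. Let $L$ be the theta bundle of degree one, with local weight $x^2$. An orthogonal basis of $H^0(M_\ell,L^m)$ consists of the theta functions $\vartheta_j$, $j\in\mathbb Z/m$, for which
\[
|\vartheta_j|=\Big|\sum_{\nu\equiv j\ (m)}e^{\sqrt{-1}\,\nu\ell y}\,e^{-\frac m2(x-\nu\ell/m)^2}\Big|,\qquad\|\vartheta_j\|^2_{L^2}=\frac{2\pi}\ell\sqrt{\frac\pi m}.
\]
Let $F$ be the distance from $x$ to $(\ell/m)\mathbb Z$. For $\ell^2\geq m$ we get $\rho_m\leq C\ell\sqrt m\,e^{-mF^2}$. Since $\int F^2d\mu=\ell^2/(12m^2)$, the first inequality follows. The second follows from $\int F\,d\mu=\ell/(4m)$ and $\int F\,d\beta_m\leq Cm^{-1/2}$.
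\qed

\end{document}
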